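\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\bS}{\mathbb S}
\newcommand{\bV}{\mathbb V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cD}{\mathcal D}
\newcommand{\cU}{\mathcal U}
\newcommand{\cC}{\mathcal C}
\newcommand{\cM}{\mathcal M}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\T}{^{\mathsf T}}
\newcommand{\inprod}[2]{\langle #1,\,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\tnorm}[1]{|\!|\!|#1|\!|\!|}
\DeclareMathOperator{\tr}{tr}

\newtheorem{assumption}{Assumption}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{remark}{Remark}

\begin{document}

\title{A complexity theorem for block Gauss-Seidel type methods in convex quadratic programming and its consequences}
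\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $\cQ x=b$ be a symmetric positive definite system of order $n$, partitioned into $s$ equal blocks and scaled so that the diagonal blocks are identities, with spectrum in $[\mu,L]$. A Gauss-Seidel sweep costs as much as a matrix-vector product, but it uses each new value at once, and so the classical lower bounds for Krylov methods do not apply to it. We determine the worst-case complexity of all methods that access $\cQ$ through adaptively chosen linear functionals. This class contains the block Gauss-Seidel, symmetric Gauss-Seidel (sGS) and symmetric SOR methods with any ordering, relaxation, momentum or Krylov acceleration. Count $n$ functionals as one sweep. When $s$ is at least of order $\log^2n$, deterministic methods need $\min\{\sqrt{L/\mu},(n/\mu)^{1/3},n\}$ sweeps to halve the error, up to a factor $\log^2 n$, and the conjugate gradient method attains this bound. When $n$ is polynomially large in $1/(\mu\epsilon)$, randomized methods need $\Theta(\mu^{-1/2}\log(1/\epsilon))$ sweeps to reach accuracy $\epsilon$, and accelerated randomized coordinate descent attains this bound. Thus no deterministic rule matches random coordinate selection: for $s=n$ and $\mu=1/4$, the two complexities are $n^{1/3}$ sweeps (up to logarithms) and $O(1)$ sweeps. It also follows that no method built from sweeps improves on the $O(1/k^2)$ rate of the accelerated block sGS method.
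\end{abstract}

\section{Introduction}

The block Gauss-Seidel (GS) method and its symmetric and over-relaxed variants \cite{Axelsson,Young} are among the oldest methods for solving a symmetric positive definite linear system $\cQ x=b$. Each of their sweeps reads the matrix once, as a matrix-vector product does, but it feeds every updated block into the next update. In this paper we determine how much can be gained from this feature in the worst case, with and without randomization.

Let $x=(x_1;\ldots;x_s)$, where $s\ge2$, $x_i\in\R^d$ and $n=sd$. The system is the optimality condition of the quadratic programming problem
\begin{equation}\label{eq-QP}
\mbox{(QP)}\qquad \min\Big\{q(x):=\frac12\inprod{x}{\cQ x}-\inprod bx \;\Big|\; x\in\R^n\Big\},
\end{equation}
whose solution we denote by $x^*$. Block methods solve systems with the diagonal blocks $Q_{i,i}$, and we regard these solves as free. After the substitution $x_i\mapsto Q_{i,i}^{1/2}x_i$, we may therefore work under the following assumption.

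\begin{assumption}\label{ass}
$\cQ$ is symmetric, $Q_{i,i}=I_d$ for $i=1,\ldots,s$, and $\mu I\preceq\cQ\preceq LI$ with $0<\mu\le1$.
\end{assumption}

We write $\cC(\mu,L)$ for the set of such matrices. Every one of them satisfies $\cQ\preceq sI$. Let $\cQ=\cU+\cD+\cU\T$, where $\cD$ is block diagonal and $\cU$ is strictly block upper triangular. Li, Sun and Toh \cite{LST} showed that a cycle of the block symmetric Gauss-Seidel (sGS) method is an exact proximal step with the proximal matrix $\cU\cD^{-1}\cU\T$, also in the presence of a nonsmooth term in $x_1$. From this they obtained an accelerated method which satisfies, after $k$ cycles,
\begin{equation}\label{eq-LST}
q(x^k)-q(x^*)\le\frac{2\norm{x^0-x^*}^2_{\widehat\cQ}}{(k+1)^2},\qquad \widehat\cQ:=(\cD+\cU)\cD^{-1}(\cD+\cU\T).
\end{equation}
Two questions arise about the best that such methods can do.

The first is whether sweeps can beat the square root of the condition number $\kappa=L/\mu$. They do so on special classes. For the model elliptic problems, the conjugate gradient (CG) method preconditioned by symmetric SOR (sSOR) needs only $O(\kappa^{1/4})$ cycles \cite{Axelsson}. This does not contradict the optimality of Krylov methods \cite{NY,Nem92}, because a triangular solve is not a matrix-vector product.

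The second is whether a deterministic method can match a randomized one. Accelerated randomized coordinate descent \cite{Nes12,LS,LLX} needs $O(\mu^{-1/2})$ sweeps, whatever the value of $L$. In contrast, for $d=1$, the cyclic order can be slower than the random order by a factor of order $n^2$ \cite{SY}, and so can the sGS order \cite{XXS}. These results concern particular methods. They leave room for a better order, a better relaxation rule, or a better use of past iterates.

We answer both questions for all methods that learn about $\cQ$ by evaluating linear functionals of it, which we call queries. One sweep is $n$ queries. Our contributions are as follows.

First, we show that every deterministic method needs
\[
k_*:=\min\big\{\sqrt{L/\mu},\ (n/\mu)^{1/3},\ n\big\}
\]
sweeps to halve the error, up to a factor $\log^2n$, as soon as $s$ is at least of order $\log^2n$. The CG method needs $O(k_*)$ sweeps. So no deterministic use of sweeps improves on CG in the worst case by more than a logarithmic factor.

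Second, we show that every randomized method needs $\Omega(\mu^{-1/2}\log(1/\epsilon))$ sweeps to reach the relative accuracy $\epsilon$, provided that $n$ exceeds a fixed power of $1/(\mu\epsilon)$. This holds already for $L=2$, and it proves that accelerated randomized coordinate descent is optimal up to a constant factor. We make no assumption on the form of the iterates.

Third, we draw the consequences for the block sGS and sSOR methods. The order $1/k^2$ in \eqref{eq-LST} cannot be improved, and the fourth-root acceleration of sSOR has no extension to general matrices. Moreover, the gap between deterministic and randomized methods is polynomial in $n$ and cannot be closed.

Lower bounds for matrix-vector products go back to Nemirovsky and Yudin \cite{NY,Nem92}; for randomized methods see \cite{BHSW,DEM}. Those arguments use the fact that $k$ products reveal the matrix only on a $k$-dimensional subspace. A single sweep already probes $n$ different vectors, so that no direction is left untouched. Rabin \cite{Rabin} proved that the \emph{exact} solution of a linear system requires of the order of $n^2$ scalar products with its rows. Lower bounds with more general linear queries have been obtained for other tasks, such as rank testing and low-rank recovery \cite{RWZ,KW}. For coordinate descent, the lower bounds in \cite{LS,HFY} assume that the iterates lie in the span of the observed partial gradients. Woodworth and Srebro \cite{WS} separated deterministic from randomized methods for finite sums. We borrow from them the idea of lengthening a hard chain after each batch of queries. Their construction, however, uses a dimension that exceeds the number of queries, whereas we must hide the chain from many more than $n$ queries in $\R^n$. Upper bounds for random orders without replacement are studied in \cite{OZ,KLY,RPCD}; the corresponding methods are also subject to our randomized lower bound. We are not aware of an earlier lower bound, in terms of the conditioning, that applies to all methods built from sweeps.

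The paper proceeds as follows. Section \ref{sec-model} defines the model, states the complexity theorem and proves its upper bounds. Sections \ref{sec-det} and \ref{sec-ran} derive the lower bounds for deterministic and for randomized methods; they can be read independently. Section \ref{sec-cons} applies the theorem to the block sGS and sSOR methods, and Section \ref{sec-concl} concludes.

We close this section with some notation. The space $\bS^n$ of symmetric matrices carries the trace inner product and the Frobenius norm $\norm\cdot_F$. The symbol $\norm\cdot$ denotes the Euclidean or the spectral norm, and $\norm x_\cQ^2=\inprod x{\cQ x}$. The letters $c$ and $C$ denote positive absolute constants, which may change from line to line.

\section{The query model and the complexity theorem}\label{sec-model}

A \emph{query} is a matrix $M\in\bS^n$, and its \emph{answer} is the number $\inprod M\cQ$. A \emph{method} receives $s,d,\mu,L$ and $b$. It makes queries one at a time, each of which may depend on all earlier answers, and then returns a vector $\hat x$. All other computation is free. A randomized method is a Borel measurable method that also receives a random seed. We may assume that a method is defined for every sequence of answers and stops when its budget of queries is spent.

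For any vector $x$, each entry of $\cQ x$ is one query. Hence a block update costs $d$ queries. A matrix-vector product, a block triangular solve, and a block GS or SOR sweep in any order each cost at most $n$ queries. A block sGS or sSOR cycle costs at most $2n$. Extrapolation, orthogonalization, proximal maps and the selection of orders or parameters from past answers cost nothing.

We call $\hat x$ an \emph{$\epsilon$-solution} if $\norm{\hat x-x^*}_\cQ\le\epsilon\norm{x^*}_\cQ$, that is, if $q(\hat x)-q(x^*)\le\epsilon^2(q(0)-q(x^*))$. Let $N_{\rm det}(\epsilon)$ be the least number of queries with which some deterministic method returns an $\epsilon$-solution for all $\cQ\in\cC(\mu,L)$ and all $b$. Define $N_{\rm ran}(\epsilon)$ in the same way for randomized methods, which must succeed with probability at least $1/2$ on each instance.

\begin{theorem}[Complexity theorem]\label{thm}
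There are absolute constants $c,C>0$ with the following properties.
\begin{enumerate}
\item[(a)] If $\mu\le1/4$, $C\le L\le s$ and $s\ge C\log^2n$, then
\[
n\Big\lfloor \frac{c\,k_*}{\log^2n}\Big\rfloor\le N_{\rm det}(1/2)\le C\,n\,k_*,\qquad k_*=\min\big\{\sqrt{L/\mu},\,(n/\mu)^{1/3},\,n\big\}.
\]
\item[(b)] If $\mu\le c$, $L\ge2$, $0<\epsilon\le1/2$ and $n\ge(\mu\epsilon)^{-C}$, then
\[
\frac{c\,n}{\sqrt\mu}\log\frac1\epsilon\le N_{\rm ran}(\epsilon)\le\frac{C\,n}{\sqrt\mu}\log\frac1\epsilon .
\]
\end{enumerate}
The upper bounds hold for all $n$, $\mu\le1\le L$ and $\epsilon\le1/2$.
\end{theorem}

The upper bounds are known, and we recall why they hold.

\begin{proof}[Proof of the upper bounds]
(a) CG uses $n$ queries per iteration. It halves the error in $O(\sqrt{L/\mu})$ iterations and terminates in $n$. For the remaining bound we follow \cite{AL}. Put $\theta=(n^2\mu)^{1/3}$. Since $\tr\cQ=n$, at most $n/\theta$ eigenvalues $\lambda_i$ exceed $\theta$. Multiply the factors $1-\lambda/\lambda_i$ for these eigenvalues by the normalized Chebyshev polynomial of degree $O(\sqrt{\theta/\mu})$ for $[\mu,\theta]$. The product has degree $O((n/\mu)^{1/3})$, equals $1$ at the origin, and has modulus at most $1/2$ on the spectrum.

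(b) The accelerated randomized block coordinate method of \cite{LLX} evaluates one block of the gradient in each step. Started from $0$, it satisfies $\E\norm{x^j-x^*}_\cQ^2\le2(1-\sqrt\mu/s)^j\norm{x^*}_\cQ^2$. Take $j=\lceil s\mu^{-1/2}\log(4/\epsilon^2)\rceil$ and apply Markov's inequality.
\end{proof}

\begin{remark}
The model counts the numbers extracted from $\cQ$, not arithmetic operations. A method that reads entries of $\cQ$, for example to form an incomplete factorization or to maintain the full gradient for a greedy rule, is charged for the entries it reads. The lower bounds are therefore not statements about running time, and they say nothing about matrices with a few nonzero entries in each row.
\end{remark}

\section{Derivation of the lower bound for deterministic methods}\label{sec-det}

We answer the queries in batches. After each batch we add one link to a weighted path inside the matrix. Each link is accompanied by a correction that makes it invisible to all earlier queries, and the sum of the corrections will be small in the spectral norm. A short path and a long path then give the same answers but different solutions.

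Put $r=\lceil4\log n\rceil$ and $\tnorm Y=(\E\norm Y^r)^{1/r}$ for a random matrix $Y$. A \emph{sign vector} is a uniformly distributed element of $\{-1,1\}^n$. The corrections are supplied by the following lemma, which is proved in the Appendix.

\begin{lemma}\label{lem-hide}
Let $K\subseteq\R^n$ and $\cM\subseteq\bS^n$ be subspaces with $\dim\cM\le\lambda n/10$, where $\lambda\ge1$. There are a subspace $H\subseteq K^\perp$, of codimension at most $\dim K+n/10$ in $\R^n$, and a linear map $\cE:\bS^n\to\bS^n$ with the following properties.
\begin{enumerate}
\item[(a)] For all $X$, the matrix $\cE(X)$ vanishes on $K$ and $\norm{\cE(X)}_F\le2\norm X_F$. If the range of $X$ lies in $H$, then $X-\cE(X)\perp\cM$.
\item[(b)] Let $u=S\sigma$ and $g=S'\sigma'$, where $\sigma,\sigma'$ are independent sign vectors, $S$ is fixed, $S'$ may depend on $\sigma$, and $\norm S,\norm{S'}\le\tau$. Then both $Y=\cE(ug\T+gu\T)$ and $Y=\cE(uu\T-SS\T)$ satisfy
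\[
\E Y^2\preceq C\tau^4\lambda I,\qquad \tnorm Y\le Cr\tau^2\lambda .
\]
\end{enumerate}
\end{lemma}

We also need the noncommutative Burkholder inequality \cite{JX}, with the constant of order $r$ from \cite{Ran}. Since $n^{1/r}\le e$, it takes the following form. If $V_1,\ldots,V_J\in\bS^n$ are martingale differences with $J\le n$, $\E[V_j^2\mid\mbox{past}]\preceq v^2I$ and $\tnorm{V_j}\le w$, then
\begin{equation}\label{eq-burk}
\tnorm{V_1+\cdots+V_J}\le Cr\big(\sqrt J\,v+w\big).
\end{equation}

\begin{proposition}\label{prop-det}
There is an absolute constant $c_0>0$ for which the following holds. Let $\mu\le1/4$, let $k\ge1$ be an integer, and put
\[
\ell=10(k+1),\qquad\lambda=10d+\ell,\qquad\Lambda=\max\{8,16\mu\ell^2\}.
\]
If $150\Lambda\le L$ and $\Lambda\lambda\log^2n\le c_0n$, then $N_{\rm det}(1/2)>k\lfloor n/10\rfloor$.
\end{proposition}

\begin{proof}
Fix a deterministic method, and divide its queries into $k$ consecutive batches of size $\lfloor n/10\rfloor$. For small $c_0$ we have $\ell\le\lambda\le n/20$.

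\medskip\noindent\emph{Step 1: the construction.}
Let $\sigma_0,\ldots,\sigma_\ell$ be independent sign vectors. Starting from $\cQ_{-1}=I$ and $G_{-1}=(1-\mu)I$, we perform rounds $j=0,\ldots,\ell$. Round $j$ produces matrices $\cQ_j,G_j$ and a vector $u_j$. We call it \emph{good} if
\begin{equation}\label{eq-good}
\norm{G_j-G_{-1}}\le\tfrac14,\qquad\tfrac12\le\norm{u_j}\le2,
\end{equation}
and we stop after the first round that is not good. After a good round we have $\frac12I\preceq G_j\preceq2I$, and we define
\[
\beta_j=\inprod{u_j}{G_j^{-1}u_j}^{-1},\qquad z_j=\beta_jG_j^{-1}u_j .
\]
Then $\frac18\le\beta_j\le8$, $\inprod{u_j}{z_j}=1$ and $\norm{z_j}^2\le2\norm{z_j}_{G_j}^2=2\beta_j\le16$.

The right-hand side given to the method is $b=u_0$. At the start of round $j$, for $1\le j\le k$, the method makes its $j$th batch of queries, and we answer them using $\cQ_{j-1}$. The other rounds have no queries. Let $\cM_j$ be the span of the symmetric block diagonal matrices and of all queries made so far, so that $\dim\cM_j\le nd+kn/10\le\lambda n/10$. Let $K_j={\rm span}\{z_0,\ldots,z_{j-1}\}$, and let $H_j,\cE_j$ be given by Lemma \ref{lem-hide} for $K_j$ and $\cM_j$.

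For $j\ge1$, consider the following linear functions of a vector $g$:
\[
X(g)=u_{j-1}g\T+gu_{j-1}\T,\qquad\Delta(g)=X(g)-\cE_{j-1}(X(g)).
\]
Call $g$ \emph{admissible} if
\[
g\in H_{j-1},\qquad g\perp z_{j-1},\qquad\Delta(g)z_{j-1}\in H_j,\qquad\Delta(g)\perp\mbox{the queries of round }j.
\]
For $j=0$, call $g$ admissible if $g\in H_0$. The admissible vectors form a subspace of codimension at most $3n/10+2\ell\le2n/5$. Let $B_j$ be an $n\times n$ matrix whose nonzero columns are an orthonormal basis of this subspace, and put $g_j=n^{-1/2}B_j\sigma_j$. Then $3/5\le\norm{g_j}^2\le1$.

For $j=0$, set $u_0=g_0$, $\Lambda_0=0$, $\Delta_0=Y_0=0$ and $P_0=I$. For $j\ge1$, set
\begin{gather*}
\Delta_j=\Delta(g_j),\qquad Y_j=\cE_{j-1}(X(g_j)),\qquad u_j=\Delta_jz_{j-1}=g_j-Y_jz_{j-1},\\
\Lambda_j=\Lambda+\beta_{j-1}\in[\Lambda,2\Lambda],\qquad P_j=I-z_{j-1}u_{j-1}\T .
\end{gather*}
By Lemma \ref{lem-hide}(a), $\norm{\cE_{j-1}(X(g))z_{j-1}}\le32\norm g$. Hence $u_j=S_j\sigma_j$, where $S_j$ is determined by the earlier rounds, has its range in $H_j$, and satisfies $\norm{S_j}\le33/\sqrt n$. Finally, let $\Sigma_j=S_jS_j\T$, $Z_j=\cE_j(u_ju_j\T-\Sigma_j)$ and
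\begin{align}
\cQ_j&=\cQ_{j-1}-\Lambda_j\Delta_j+(\Lambda_j+\Lambda)(u_ju_j\T-\Sigma_j-Z_j),\label{eq-Qj}\\
G_j&=G_{j-1}+\Lambda_jP_j\T Y_jP_j-(\Lambda_j+\Lambda)(\Sigma_j+Z_j).\label{eq-Gj}
\end{align}
By Lemma \ref{lem-hide}(a) and admissibility, $\cQ_j-\cQ_{j-1}\perp\cM_j$. Thus every $\cQ_j$ has identity diagonal blocks and is consistent with all answers given up to round $j$.

\medskip\noindent\emph{Step 2: the structure of $\cQ_j$.}
Suppose that rounds $0,\ldots,j$ are good. For $j\ge1$ we have $P_j\T u_{j-1}=0$, and therefore $P_j\T\Delta_jP_j=-P_j\T Y_jP_j$. We also have $\inprod{z_{j-1}}{u_j}=0$, because $u_j\in H_j\subseteq K_j^\perp$. Expanding $P_j\T\Delta_jP_j$ now gives
\[
\Delta_j=u_{j-1}u_j\T+u_ju_{j-1}\T-P_j\T Y_jP_j .
\]
Insert this into \eqref{eq-Qj} and use \eqref{eq-Gj} and $\Lambda_j=\Lambda+\beta_{j-1}$. By induction,
\begin{equation}\label{eq-struct}
\cQ_j=\mu I+\Big(G_j-\sum_{i<j}\beta_iu_iu_i\T\Big)+\sum_{i=1}^j\Lambda_i(u_{i-1}-u_i)(u_{i-1}-u_i)\T+\Lambda u_ju_j\T .
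\end{equation}

The increment $G_j-G_{j-1}$ vanishes on $K_j$. This is clear for $\Sigma_j$ and $Z_j$. For the remaining term, note that $P_jz_{j-1}=0$, while $P_jz_i=z_i$ and $Y_jz_i=0$ for $i<j-1$. Consequently $G_jz_i=\beta_iu_i$ for all $i\le j$. Since $u_i\perp z_{i'}$ for $i'<i$ and $G_j$ is symmetric, it follows that
\begin{equation}\label{eq-biorth}
\inprod{u_i}{z_{i'}}=\delta_{ii'},\qquad\inprod{z_i}{G_jz_{i'}}=\beta_i\delta_{ii'},\qquad 0\le i,i'\le j.
\end{equation}
Bessel's inequality in the inner product of $G_j$ gives $\sum_{i\le j}\beta_iu_iu_i\T\preceq G_j$. So the bracket in \eqref{eq-struct} is positive semidefinite, and $\sum_{i\le j}u_iu_i\T\preceq16I$. We conclude that $\mu I\preceq\cQ_j\preceq(3+144\Lambda)I\preceq LI$, that is, $\cQ_j\in\cC(\mu,L)$.

\medskip\noindent\emph{Step 3: all rounds are good for some choice of signs.}
Let $\cF_j$ be generated by $\sigma_0,\ldots,\sigma_j$. In rounds that are not performed, set $Y_j=Z_j=\Sigma_j=0$. We bound the partial sums of the three kinds of terms in \eqref{eq-Gj}, using Lemma \ref{lem-hide}(b) with $\tau=33/\sqrt n$.

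The terms $(\Lambda_j+\Lambda)\Sigma_j$ have total norm at most $C\Lambda\ell/n$. The terms $(\Lambda_j+\Lambda)Z_j$ are martingale differences which satisfy the hypotheses of \eqref{eq-burk} with $v=C\Lambda\sqrt\lambda/n$ and $w=Cr\Lambda\lambda/n$.

The terms $V_j=\Lambda_jP_j\T Y_jP_j$ satisfy $\E[V_j\mid\cF_{j-1}]=0$. Conditionally on $\cF_{j-2}$, the map $\cE_{j-1}$ is fixed, and Lemma \ref{lem-hide}(b) applies to $Y_j$ with $u=u_{j-1}$ and $g=g_j$. (Take $S'=0$ if round $j$ is not performed.) Since $\norm{P_j}\le9$, we get $\tnorm{V_j}\le Cr\Lambda\lambda/n$. Moreover, for a unit vector $y$,
\[
\norm{V_jy}^2\le C\Lambda^2\big(\norm{Y_jy}^2+\norm{Y_j}^2\inprod{u_{j-1}}y^2\big).
\]
We have $\E[\inprod{u_{j-1}}y^4\mid\cF_{j-2}]\le3\tau^4$. By the Cauchy-Schwarz inequality and $\lambda\le n$,
\[
\E[V_j^2\mid\cF_{j-2}]\preceq C\Lambda^2\Big(\frac\lambda{n^2}+\frac{r^2\lambda^2}{n^3}\Big)I\preceq\frac{Cr^2\Lambda^2\lambda}{n^2}I .
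\]
We may therefore apply \eqref{eq-burk} separately to the $V_j$ with even $j$ and to those with odd $j$.

As $\ell\le\lambda$, each partial sum of these three martingales has $\tnorm\cdot$ at most $Cr^2\Lambda\lambda/n$. Also $\tnorm{Y_j}\le Cr\lambda/n$. These are at most $n$ random matrices. By Markov's inequality, each exceeds $e$ times its bound with probability at most $e^{-r}\le n^{-4}$. So, if $c_0$ is small, there is a choice of signs for which
\[
\norm{G_j-G_{-1}}\le\tfrac14,\qquad\norm{Y_j}\le\tfrac1{16}
\]
in every round that is performed. The second inequality gives $\norm{u_j-g_j}\le1/4$. Thus \eqref{eq-good} holds in every round that is performed, and so all rounds are performed and are good.

\medskip\noindent\emph{Step 4: two instances with the same answers.}
The matrices $\cQ_k$ and $\cQ_\ell$ belong to $\cC(\mu,L)$ and are consistent with all answers. Hence the method returns the same $\hat x$ for both. Put
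\[
\phi_j=\inprod b{\cQ_j^{-1}b}=\max_{y\ne0}\frac{\inprod by^2}{\norm y_{\cQ_j}^2}.
\]
Since $b=\sum_{i=1}^k(u_{i-1}-u_i)+u_k$, the Cauchy-Schwarz inequality and \eqref{eq-struct} give $\phi_k\le(k+1)/\Lambda$.

For $\phi_\ell$, take $y=\sum_{i<\ell}(1-i/\ell)z_i$. By \eqref{eq-biorth}, $\inprod{u_i}y=1-i/\ell$ for $0\le i\le\ell$, the bracket in \eqref{eq-struct} with $j=\ell$ vanishes on $y$, and $\norm y^2\le2\norm y_{G_\ell}^2\le16\ell$. Therefore
\[
\norm y_{\cQ_\ell}^2\le16\mu\ell+\frac{2\Lambda}\ell\le\frac{3\Lambda}\ell,\qquad\phi_\ell\ge\frac\ell{3\Lambda}>3\phi_k .
\]
Any $1/2$-solution for $\cQ_j$ satisfies $|\inprod b{\hat x}-\phi_j|\le\norm{x^*}_{\cQ_j}\norm{\hat x-x^*}_{\cQ_j}\le\phi_j/2$. This cannot hold for both $j=k$ and $j=\ell$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm}(a)]
Let $k_0=\lfloor ck_*/\log^2n\rfloor$, which we may assume to be positive, and take $k=11k_0$. Then $k\lfloor n/10\rfloor\ge nk_0$, and $\ell\le c'k_*/\log^2n$ with $c'=120c$. In particular $\mu\ell^2\le c'^2L/\log^4 n$, so that $150\Lambda\le L$ if $C$ is large and $c$ is small. Using $s\ge C\log^2n$, $L\le s$, $k_*\le n$ and $\mu k_*^3\le n$, we obtain
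\[
\Lambda\lambda\log^2n\le(8+16\mu\ell^2)(10d+\ell)\log^2n\le\big(80/C+8c'+160c'^2+16c'^3\big)n\le c_0n .
\]
Now apply Proposition \ref{prop-det}.
\end{proof}

\section{Derivation of the lower bound for randomized methods}\label{sec-ran}

Here the hard instance is a Gaussian matrix whose spectrum nearly reaches zero. The idea is that, at any time, only a fraction $O(\sqrt\mu)$ of the remaining variance of the solution is linear in the unobserved part of the matrix. A constant fraction of a sweep cannot remove more than a constant multiple of that linear part.

Let $m=d\lfloor s/2\rfloor\in[n/3,n/2]$. Let $\bV\subset\bS^{2m}$ consist of the matrices whose two diagonal $m\times m$ blocks are zero, and let $\Xi$ be a standard Gaussian element of $\bV$. Put $\nu=2/m$ and $W=\sqrt\nu\,\Xi$, so that the off-diagonal block of $W$ has independent $N(0,1/m)$ entries. With $\zeta=2+8\mu$ and $e_1$ the first unit vector, the instance is
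\begin{equation}\label{eq-inst}
\cQ={\rm diag}(I-W/\zeta,\ I_{n-2m}),\qquad b=e_1/\zeta .
\end{equation}
We ignore the last $n-2m$ coordinates from now on. Let $\Omega$ be the event $\norm W<2+4\mu$. On $\Omega$ we have $\cQ\in\cC(\mu,2)$, provided that $\mu\le1/4$. By \cite[Theorem II.13]{DS}, $\Pr(\Omega^c)\le e^{-8m\mu^2}$.

\begin{proposition}\label{prop-ran}
There are absolute constants $c_1,C_1>0$ for which the following holds. Suppose that
\begin{equation}\label{eq-range}
\mu\le c_1,\qquad0<\delta\le\mu^2,\qquad n\ge\delta^{-C_1},\qquad T\le c_1n\mu^{-1/2}\log(1/\delta).
\end{equation}
For any method with $T$ queries, the probability that $\Omega$ occurs and the output is a $\delta$-solution of \eqref{eq-inst} is at most $e^{-\sqrt m}$.
\end{proposition}

We take $c_1=1/2880$. By fixing the seed, it suffices to treat deterministic methods. An answer is an affine function of $\Xi$. After projection onto $\bV$ and orthogonalization, and after adding further queries at the end, we may thus assume that the queries $M_1,\ldots,M_{m^2}$ form an orthonormal basis of $\bV$. Here $M_t$ is a function of the earlier answers $\xi_i=\inprod{M_i}\Xi$, $i<t$, and the output depends only on $\xi_1,\ldots,\xi_T$. We call such a sequence $(M_t)$ a \emph{strategy}. Let $\cF_t$ be generated by $\xi_1,\ldots,\xi_t$. By rotational invariance and induction on $t$, the $\xi_t$ are independent $N(0,1)$ variables, and given $\cF_t$ the component of $\Xi$ orthogonal to $M_1,\ldots,M_t$ is standard Gaussian. We also have
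\begin{equation}\label{eq-basis}
\nu\sum_{t=1}^{m^2}M_t^2=I,\qquad\nu\norm{M_t}^2\le\frac1m .
\end{equation}
Indeed, the sum does not depend on the orthonormal basis and can be computed in the standard one, and the eigenvalues of $M_t$ come in pairs of opposite sign.

Let $f$ be a smooth nondecreasing function with $f(\theta)=(\zeta-\theta)^{-1}$ for $\theta\le2+4\mu$, and with $0<f\le\mu^{-1}$ and $f'\le\mu^{-2}$ everywhere. Put
\[
R=f(W),\qquad x=Re_1,\qquad R_t=\E[R\mid\cF_t],\qquad x_t=\E[x\mid\cF_t].
\]
On $\Omega$ we have $x=x^*$. As functions of $\Xi$, both $R$ (in the Frobenius norm) and $x$ are Lipschitz with constant $\sqrt\nu\mu^{-2}$.

\begin{lemma}\label{lem-mmse}
Under \eqref{eq-range}, with $C_1$ large enough, every strategy satisfies $\E\norm{x-x_T}^2\ge\delta^{1/4}$.
\end{lemma}

\begin{proof}
We write $\eta$ for any quantity of modulus at most $C\delta^{-C}m^{-c}$, and call it negligible. The numbers $1/\mu$ and $\nu T$ are at most $C\delta^{-C}$. Multiplying by such numbers and taking square roots preserve negligibility.

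\medskip\noindent\emph{Step 1: the first two moments.}
Define $\rho\in(0,1)$ by $\rho+1/\rho=\zeta$. Then $(1-\rho)^2=8\mu\rho$, so $c\sqrt\mu\le1-\rho^2\le6\sqrt\mu$. The law of $W$ is invariant under orthogonal changes of basis in each half and under the exchange of the halves. Hence $\E R$ and $\E R^2$ are multiples of $I$. The eigenvalues of $W$ are plus and minus the singular values of its off-diagonal block. By \cite{Bai}, their expected distribution is within Kolmogorov distance $Cm^{-c}$ of the semicircle law on $[-2,2]$. The integrals of $f$ and $f^2$ against that law are $\rho$ and $\rho^2/(1-\rho^2)$. Since $f$ is monotone and bounded by $1/\mu$,
\begin{equation}\label{eq-mom}
R_0=(\rho+\eta)I,\qquad\E\norm x^2=\frac{\rho^2}{1-\rho^2}+\eta .
\end{equation}

\medskip\noindent\emph{Step 2: the gain from a group of queries.}
Let $\Phi$ be a smooth Lipschitz function of $\Xi$ with values in a Euclidean space. Write $\Phi_t=\E[\Phi\mid\cF_t]$, and let $\partial_t$ be the derivative in the direction $M_t$. Given $\cF_{t-1}$, the variable $\Phi_t$ is a function of $\xi_t$ with derivative $\E[\partial_t\Phi\mid\cF_t]$. The Gaussian Poincar\'e inequality therefore gives
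\begin{equation}\label{eq-poin}
\E\norm{\Phi_t-\Phi_{t-1}}^2\le\E\big\|\E[\partial_t\Phi\mid\cF_t]\big\|^2 .
\end{equation}
Two consequences of the Poincar\'e inequality will be used:
\begin{equation}\label{eq-small}
\E\norm{R_T-R_0}_F^2\le\nu T\mu^{-4},\qquad\E\norm{M_t(x-x_j)}^2\le\nu\mu^{-4}\quad(t\le j).
\end{equation}
The first is the sum of \eqref{eq-poin} for $\Phi=R$. For the second, condition on $\cF_j$, so that $M_t$ is fixed. Each entry of $M_tx$ then has variance at most $\nu\mu^{-4}$ times the squared norm of the corresponding row of $M_t$.

Define
\[
v_j=\E\norm{x_j}^2,\qquad a_j=\nu\sum_{t\le j}\E\norm{M_tx}^2 .
\]
By \eqref{eq-basis}, both are at most $\mu^{-2}$. Fix $0\le i<j\le T$. For random vectors $w_t$, put $[w_t]=(\nu\sum_{i<t\le j}\E\norm{w_t}^2)^{1/2}$; this satisfies the triangle inequality. On $\Omega$ we have $\partial_tx=\sqrt\nu RM_tx$. Off $\Omega$, the two sides differ by at most $2\sqrt\nu\mu^{-2}$. As $\E[R-R_T\mid\cF_t]=0$ for $t\le T$,
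\[
\E[RM_tx\mid\cF_t]=\E\big[R_0M_tx+(R_T-R_0)M_tx+(R-R_T)M_t(x-x_t)\bigm|\cF_t\big].
\]
By orthogonality of martingale differences, \eqref{eq-poin} and Jensen's inequality,
\[
\sqrt{v_j-v_i}\le[R_0M_tx]+[(R_T-R_0)M_tx]+[(R-R_T)M_t(x-x_t)]+2\mu^{-2}\sqrt{\nu T\Pr(\Omega^c)} .
\]
The last two terms are negligible, by \eqref{eq-small} and the bound on $\Pr(\Omega^c)$. For the second term we use that the $M_t$ are orthonormal in every realization. For any matrix $Y$ with rows $y_a\T$, Bessel's inequality gives
\[
\sum_t\norm{YM_tx}^2=\sum_a\sum_t\inprod{M_t}{y_ax\T}^2\le\norm Y_F^2\norm x^2 .
\]
Hence the square of the second term is at most $\nu\cdot\nu T\mu^{-6}$, which is negligible. With \eqref{eq-mom}, we have proved
\begin{equation}\label{eq-gain}
v_j-v_i\le\rho^2(a_j-a_i)+\eta .
\end{equation}

\medskip\noindent\emph{Step 3: a quarter of $m$ queries.}
Suppose that $j-i\le m/4$. By the second bound in \eqref{eq-small}, $\nu\sum_{t\le i}\E\norm{M_tx_i}^2=a_i+\eta$. The identity in \eqref{eq-basis} then gives
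\[
[M_tx_i]^2\le v_i-a_i+\eta .
\]
The inequality in \eqref{eq-basis}, the bound $\E\norm{x_t-x_i}^2\le v_j-v_i$ for $i<t\le j$, and \eqref{eq-gain} give
\[
[M_t(x_t-x_i)]^2\le\tfrac14(v_j-v_i)\le\tfrac14(a_j-a_i)+\eta .
\]
Finally, $[M_t(x-x_t)]$ is negligible by \eqref{eq-small}. Since $\sqrt{a_j-a_i}=[M_tx]$ is at most the sum of these three brackets, we obtain
\begin{equation}\label{eq-window}
a_j-a_i\le4(v_i-a_i)+\eta .
\end{equation}

\medskip\noindent\emph{Step 4: iteration.}
Put $h_j=\rho^2-(1-\rho^2)a_j$. By \eqref{eq-gain} and $v_0=\rho^2+\eta$, we have $v_i\le\rho^2+\rho^2a_i+\eta$, that is, $v_i-a_i\le h_i+\eta$. So \eqref{eq-window} yields
\[
h_j\ge\big(1-4(1-\rho^2)\big)h_i-\eta\qquad\mbox{whenever }0<j-i\le m/4 .
\]
Here $4(1-\rho^2)\le24\sqrt\mu\le1/2$. We can cover $[0,T]$ by at most $1+5T/m$ such intervals. Using \eqref{eq-range} and $n\le3m$,
\[
h_T\ge\tfrac12\rho^2\exp(-240\sqrt\mu\,T/m)-\eta\ge\tfrac12\rho^2\delta^{1/4}-\eta .
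\]
By \eqref{eq-mom} and \eqref{eq-gain},
\[
\E\norm{x-x_T}^2=\E\norm x^2-v_T\ge\frac{\rho^2}{1-\rho^2}-\rho^2-\rho^2a_T-\eta=\frac{\rho^2h_T}{1-\rho^2}-\eta\ge3\delta^{1/4}-\eta ,
\]
where we used $\rho^4/(1-\rho^2)\ge6$. For large $C_1$, the last $\eta$ is at most $\delta$.
\end{proof}

A bound on the mean square error does not by itself exclude success with constant probability. To exclude it, we show that a method which succeeds occasionally can be turned into one which is accurate in mean square.

\begin{proof}[Proof of Proposition \ref{prop-ran}]
The answers $\xi\in\R^{m^2}$ determine the matrix through $\Xi(\xi)=\sum_t\xi_tM_t(\xi_1,\ldots,\xi_{t-1})$. Let $A$ be the set of $\xi$ for which $\Omega$ occurs and the output $\hat x(\xi)$ is a $\delta$-solution. Suppose that its Gaussian measure $\pi$ is positive. For $\xi\in A$,
\[
\norm{\hat x(\xi)-x(\Xi(\xi))}\le\mu^{-1/2}\delta\norm{x^*}_\cQ\le\frac{\delta\norm b}\mu\le\tfrac12\delta^{1/2}.
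\]
Let $\Psi$ be the increasing triangular map that sends the standard Gaussian measure to its normalized restriction to $A$. Thus $\Psi_t$ depends only on the first $t$ coordinates. If $\xi'$ is standard Gaussian, Talagrand's inequality for this map \cite{Tal,BKM} states that $\E\norm{\Psi(\xi')-\xi'}^2\le2\log(1/\pi)$.

Define a new strategy. On receiving the answers $\xi'$, it passes $\xi=\Psi(\xi')$ to the original method, makes the queries $M_t(\xi_1,\ldots,\xi_{t-1})$, and returns $\hat x(\xi)$. This is legitimate because $\Psi$ is triangular, and the output depends only on $\xi'_1,\ldots,\xi'_T$. The matrix $\Xi'=\sum_t\xi_t'M_t(\xi_1,\ldots,\xi_{t-1})$ is standard Gaussian, the answers for it are $\xi'$, and $\norm{\Xi'-\Xi(\xi)}_F=\norm{\xi'-\xi}$. Since $\xi\in A$ almost surely, Lemma \ref{lem-mmse} applied to the new strategy gives
\[
\delta^{1/8}\le\big(\E\norm{x(\Xi')-\hat x(\xi)}^2\big)^{1/2}\le\mu^{-2}\sqrt{2\nu\log(1/\pi)}+\tfrac12\delta^{1/2}.
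\]
Hence $\log(1/\pi)\ge m\mu^4\delta^{1/4}/16$, which is at least $\sqrt m$ for large $C_1$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm}(b)]
Take a method that uses $N=N_{\rm ran}(\epsilon)$ queries. Put $J=\lceil2\log(1/\mu)/\log(1/\epsilon)\rceil$ and $\delta=\epsilon^J\in[\mu^2\epsilon,\mu^2]$. Run the method $J$ times with independent seeds, each time on the current residual, and add up the outputs. This takes at most $J(N+n)$ queries. On every matrix in $\cC(\mu,2)$ it gives a $\delta$-solution with probability at least $2^{-J}$. For the instance \eqref{eq-inst}, the probability in Proposition \ref{prop-ran} is then at least $2^{-J-1}$. If $C$ is large, this exceeds $e^{-\sqrt m}$, and $n\ge\delta^{-C_1}$. So the last condition in \eqref{eq-range} must fail:
\[
J(N+n)>c_1n\mu^{-1/2}J\log(1/\epsilon).
\]
For small $\mu$, this gives $N\ge\frac12c_1n\mu^{-1/2}\log(1/\epsilon)$.
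\end{proof}

\section{Consequences for the block sGS and block sSOR methods}\label{sec-cons}

We first return to the rate \eqref{eq-LST}, with $x^0=0$.

\begin{corollary}\label{cor-rate}
Let $k\ge1$ and $n\ge(Ck)^C$. For every deterministic or randomized method that makes at most $kn$ queries, there are $b\neq0$ and a matrix $0\prec\cQ\preceq2I$ with identity diagonal blocks such that $\widehat\cQ\preceq3I$ and
\[
\E\,q(\hat x)-q(x^*)\ge\frac{c\,\norm{x^*}_{\widehat\cQ}^2}{k^2}.
\]
\end{corollary}

\begin{proof}
Take $\epsilon=1/2$ and $\mu=c'/k^2$, with $c'$ so small that the lower bound in Theorem \ref{thm}(b) exceeds $kn$. The proof of that bound uses only matrices of the form \eqref{eq-inst} with $\norm W<2+4\mu$. So for one of these matrices and some $b\ne0$, the method fails with probability at least $1/2$. In case of failure, $q(\hat x)-q(x^*)>\frac18\norm{x^*}_\cQ^2\ge\frac\mu8\norm{x^*}^2$. Finally, $\norm\cU=\norm W/\zeta<1$, so that $\widehat\cQ=\cQ+\cU\cU\T\preceq3I$.
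\end{proof}

Thus the estimate \eqref{eq-LST} is the best of its form, up to a constant, for any number $s\ge2$ of blocks. The same is true for the composite problems of \cite{LST}, which contain \eqref{eq-QP}.

\begin{remark}
Theorem \ref{thm}(b) with $L=2$ shows that $\Omega(\sqrt\kappa\log(1/\epsilon))$ sweeps are necessary in the worst case. This covers CG preconditioned by block sSOR, even if the order and the relaxation parameters vary with the block and the iteration, are random, and depend on all earlier answers. The $O(\kappa^{1/4})$ behavior on model problems therefore depends on their special structure.
\end{remark}

Next we compare the two parts of Theorem \ref{thm}. The upper bound in (b) holds with no restriction on $n$, and $k_*\sqrt\mu=\min\{\sqrt L,(n^2\mu)^{1/6}\}$ when $n^2\mu\ge1$. This gives the following statement.

\begin{corollary}\label{cor-gap}
Under the hypotheses of Theorem \ref{thm}(a), if $n^2\mu\ge1$ and $k_*\ge C\log^2n$, then
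\[
\frac{N_{\rm det}(1/2)}{N_{\rm ran}(1/2)}\ge\frac{c\min\{\sqrt L,\ (n^2\mu)^{1/6}\}}{\log^2n}.
\]
In particular, for large $n$ and matrices with unit diagonal and $\cQ\succeq\frac14I$,
\[
N_{\rm ran}(1/2)\le Cn,\qquad\frac{c\,n^{4/3}}{\log^2n}\le N_{\rm det}(1/2)\le Cn^{4/3}.
\]
\end{corollary}

\begin{remark}
The slow behavior of the cyclic and sGS orders found in \cite{SY,XXS} can be reduced by a different deterministic method, namely CG. Corollary \ref{cor-gap} shows that it cannot be removed. In particular, there is no pseudorandom order, however it is generated, that works for all matrices as well as a random order does.
\end{remark}

\section{Conclusion}\label{sec-concl}

We have determined the worst-case number of sweeps needed to solve a block convex quadratic programming problem, over all methods that access the matrix through linear functionals. Among deterministic methods, CG with block diagonal scaling is optimal up to a factor $\log^2n$. Among randomized methods, accelerated coordinate descent is optimal up to a constant, once the dimension is polynomially large. In the worst case, therefore, any advantage of Gauss-Seidel type updates over matrix-vector products beyond a logarithmic factor comes from randomization. We do not know whether the factor $\log^2n$ can be removed, or whether the randomized bound $n/\sqrt\mu$ persists down to $\mu$ of order $n^{-2}$.

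\section*{Appendix: Proof of Lemma \ref{lem-hide}}

We work in the space $K^\perp$. We replace each element of $\cM$ by its compression to $K^\perp$, and we extend matrices on $K^\perp$ by zero. This does not change inner products with matrices that vanish on $K$. If $\cM=\{0\}$, take $H=K^\perp$ and $\cE=0$.

\medskip\noindent\emph{A scaling of $\cM$.}
The first step is a matrix version of Lewis's change of density \cite{Lewis}. Fix an orthonormal basis $(A_t)$ of $\cM$. For an invertible $B$, let $\Gamma(B)$ be the Gram matrix of the matrices $B\T A_tB$, and put
\[
\psi(B)=\tfrac14\log\det\Gamma(B)+\lambda\big(\tfrac12\norm{B^{-1}}_F^2+\log|\det B|\big).
\]
The first term is at least $(\dim\cM)\log\varsigma_{\min}$, and the second equals $\lambda\sum_i(\frac12\varsigma_i^{-2}+\log\varsigma_i)$, where the $\varsigma_i$ are the singular values of $B$. Hence $\psi$ tends to $+\infty$ if a singular value tends to $0$ or to $\infty$, and so it attains its minimum. As $\psi(B)$ depends only on $BB\T$, there is a minimizer $D\succ0$.

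A change of basis in $\cM$ alters $\psi$ by a constant. We may therefore assume that the matrices $\tilde A_t=DA_tD$ are orthonormal. For symmetric $Y$, the derivative of $\psi(D(I+\theta Y))$ at $\theta=0$ is $\inprod Y{\sum_t\tilde A_t^2-\lambda(D^{-2}-I)}$. Thus
\begin{equation}\label{eq-lewis}
\sum_t\tilde A_t^2=\lambda(D^{-2}-I).
\end{equation}
It follows that $D\preceq I$ and $\tr(D^{-2}-I)=\dim\cM/\lambda\le n/10$. Let $H$ be the span of the eigenvectors of $D^{-2}$ with eigenvalues at most $2$. Its codimension in $K^\perp$ is at most $n/10$. With $\Pi$ the orthogonal projection onto $H$, define
\[
N_t=\Pi D^{-1}\tilde A_tD^{-1}\Pi,\qquad F_t=D\tilde A_tD,\qquad\cE(X)=\sum_t\inprod{N_t}XF_t .
\]

\medskip\noindent\emph{Proof of (a).}
The matrix $\cE(X)$ vanishes on $K$. It equals $D\tilde XD$, where $\tilde X$ is the orthogonal projection of $D^{-1}\Pi X\Pi D^{-1}$ onto $D\cM D$. Since $\norm{D^{-1}\Pi}^2\le2$ and $D\preceq I$,
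\begin{equation}\label{eq-bessel}
\norm{\cE(X)}_F^2\le\sum_t\inprod{N_t}X^2\le4\norm X_F^2 .
\end{equation}
If $X=\Pi X\Pi$ and $M\in\cM$, then $\inprod M{\cE(X)}=\inprod{DMD}{D^{-1}XD^{-1}}=\inprod MX$.

\medskip\noindent\emph{Reduction of (b) to Gaussian vectors.}
Let $\gamma,\gamma'$ be independent standard Gaussian vectors. A sign vector $\sigma$ can be realized as the signs of $\gamma$, and then
\[
\sigma=\sqrt{\tfrac\pi2}\,\E[\gamma\mid\sigma],\qquad\sigma\sigma\T-I=\tfrac\pi2\,\E[\gamma\gamma\T-\gamma'\gamma'^{\mathsf T}\mid\sigma].
\]
We have $\gamma\gamma\T-\gamma'\gamma'^{\mathsf T}=\alpha\alpha'^{\mathsf T}+\alpha'\alpha\T$, where $\alpha,\alpha'=(\gamma\pm\gamma')/\sqrt2$ are again independent standard Gaussian vectors. Also, if $\norm S\le\tau$, then adding a suitable independent centered Gaussian vector to $S\gamma$ gives a vector distributed as $\tau\gamma$. Apply Jensen's inequality to one factor at a time, starting with $g$ conditionally on $\sigma$ in the first case. For both matrices $Y$ in (b) and every convex function $\Phi$, we get
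\[
\E\,\Phi(Y)\le\E\,\Phi(\pi\tau^2Y_\circ),\qquad Y_\circ=\sum_t\inprod\gamma{N_t\gamma'}F_t .
\]
The functions $Y\mapsto\norm{Yy}^2$ and $Y\mapsto\norm Y^r$ are convex. It thus suffices to prove $\E Y_\circ^2\preceq4\lambda I$ and $\tnorm{Y_\circ}\le Cr\lambda$.

\medskip\noindent\emph{Proof of (b).}
By \eqref{eq-lewis},
\[
\sum_tF_t^2\preceq D\Big(\sum_t\tilde A_t^2\Big)D\preceq\lambda I,\qquad\sum_tN_t^2\preceq2\Pi D^{-1}\Big(\sum_t\tilde A_t^2\Big)D^{-1}\Pi\preceq4\lambda I .
\]
By \eqref{eq-bessel}, the Gram matrix of the $N_t$ has norm at most $4$. Hence
\[
\E Y_\circ^2=\sum_{t,t'}\inprod{N_t}{N_{t'}}F_tF_{t'}\preceq4\sum_tF_t^2\preceq4\lambda I .
\]

For the second bound we use the noncommutative Khintchine inequality \cite[Section 9.8]{Pisier}. For fixed matrices $O_a$ with at most $n^2$ rows and columns, it gives
\[
\tnorm{\textstyle\sum_a\gamma_aO_a}\le C\sqrt r\max\Big\{\big\|\textstyle\sum_aO_aO_a\T\big\|,\ \big\|\sum_aO_a\T O_a\big\|\Big\}^{1/2}.
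\]
Given $\gamma$, we have $Y_\circ=\sum_a\gamma_a'O_a$ with the symmetric matrices $O_a=\sum_t(N_t\gamma)_aF_t$. So $\tnorm{Y_\circ}\le C\sqrt r\,\tnorm{\mathbf O}$, where
\[
\mathbf O=[O_1,\ldots,O_n]=\sum_a\gamma_a\mathbf O_a,\qquad\mathbf O_a=\sum_t(N_te_a)\T\otimes F_t .
\]
These coefficients satisfy
\[
\sum_a\mathbf O_a\mathbf O_a\T=\sum_{t,t'}\inprod{N_t}{N_{t'}}F_tF_{t'}\preceq4\lambda I,\qquad\sum_a\mathbf O_a\T\mathbf O_a=\Big(\sum_tN_t\otimes F_t\Big)^2 .
\]
Writing $N_t\otimes F_t=(N_t\otimes I)(I\otimes F_t)$ shows that $\norm{\sum_tN_t\otimes F_t}\le\norm{\sum_tN_t^2}^{1/2}\norm{\sum_tF_t^2}^{1/2}\le2\lambda$. A second application of the Khintchine inequality, with $\lambda\ge1$, gives $\tnorm{\mathbf O}\le C\sqrt r\,\lambda$. Therefore $\tnorm{Y_\circ}\le Cr\lambda$. \qed

\begin{thebibliography}{99}\small
\bibitem{Axelsson} O. Axelsson, \emph{Iterative Solution Methods}, Cambridge University Press, 1994.
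\bibitem{AL} O. Axelsson and G. Lindskog, On the rate of convergence of the preconditioned conjugate gradient method, \emph{Numer. Math.} 48 (1986), 499--523.
\bibitem{Bai} Z. D. Bai, Convergence rate of expected spectral distributions of large random matrices. Part II. Sample covariance matrices, \emph{Ann. Probab.} 21 (1993), 649--672.
\bibitem{BKM} V. I. Bogachev, A. V. Kolesnikov and K. V. Medvedev, Triangular transformations of measures, \emph{Sb. Math.} 196 (2005), 309--335.
\bibitem{BHSW} M. Braverman, E. Hazan, M. Simchowitz and B. Woodworth, The gradient complexity of linear regression, \emph{COLT}, 2020.
\bibitem{DS} K. R. Davidson and S. J. Szarek, Local operator theory, random matrices and Banach spaces, in \emph{Handbook of the Geometry of Banach Spaces}, Vol. I, North-Holland, 2001.
\bibitem{DEM} M. Derezi\'nski, E. N. Epperly and R. A. Meyer, The matrix-vector complexity of $Ax=b$, preprint, 2026.
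\bibitem{HFY} R. Hannah, F. Feng and W. Yin, A2BCD: Asynchronous acceleration with optimal complexity, \emph{ICLR}, 2019.
\bibitem{JX} M. Junge and Q. Xu, Noncommutative Burkholder/Rosenthal inequalities, \emph{Ann. Probab.} 31 (2003), 948--995.
\bibitem{KW} P. Kacham and D. P. Woodruff, Lower bounds on adaptive sensing for matrix recovery, \emph{NeurIPS}, 2023.
\bibitem{KLY} D. Kim, J. Lee and C. Yun, Provable benefit of random permutations over uniform sampling in stochastic coordinate descent, \emph{ICML}, 2025; arXiv:2505.23152.
\bibitem{LS} Y. T. Lee and A. Sidford, Efficient accelerated coordinate descent methods and faster algorithms for solving linear systems, \emph{FOCS}, 2013.
\bibitem{Lewis} D. R. Lewis, Finite dimensional subspaces of $L_p$, \emph{Studia Math.} 63 (1978), 207--212.
\bibitem{LST} X. Li, D. Sun and K.-C. Toh, A block symmetric Gauss-Seidel decomposition theorem for convex composite quadratic programming and its applications, \emph{Math. Program.} 175 (2019), 395--418.
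\bibitem{LLX} Q. Lin, Z. Lu and L. Xiao, An accelerated randomized proximal coordinate gradient method and its application to regularized empirical risk minimization, \emph{SIAM J. Optim.} 25 (2015), 2244--2273.
\bibitem{Nem92} A. S. Nemirovsky, Information-based complexity of linear operator equations, \emph{J. Complexity} 8 (1992), 153--175.
\bibitem{NY} A. S. Nemirovsky and D. B. Yudin, \emph{Problem Complexity and Method Efficiency in Optimization}, Wiley, 1983.
\bibitem{Nes12} Yu. Nesterov, Efficiency of coordinate descent methods on huge-scale optimization problems, \emph{SIAM J. Optim.} 22 (2012), 341--362.
\bibitem{OZ} P. Oswald and W. Zhou, Random reordering in SOR-type methods, arXiv:1510.04727.
\bibitem{Pisier} G. Pisier, \emph{Introduction to Operator Space Theory}, Cambridge University Press, 2003.
\bibitem{Rabin} M. O. Rabin, Solving linear equations by means of scalar products, in \emph{Complexity of Computer Computations}, Plenum, 1972.
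\bibitem{Ran} N. Randrianantoanina, Conditioned square functions for noncommutative martingales, \emph{Ann. Probab.} 35 (2007), 1039--1070.
\bibitem{RWZ} C. Rashtchian, D. P. Woodruff and H. Zhu, Vector-matrix-vector queries for solving linear algebra, statistics, and graph problems, \emph{APPROX/RANDOM}, 2020.
\bibitem{SY} R. Sun and Y. Ye, Worst-case complexity of cyclic coordinate descent: $O(n^2)$ gap with randomized version, \emph{Math. Program.} 185 (2021), 487--520.
\bibitem{Tal} M. Talagrand, Transportation cost for Gaussian and other product measures, \emph{Geom. Funct. Anal.} 6 (1996), 587--600.
\bibitem{RPCD} \emph{Tight complexity of randomly permuted coordinate descent}, arXiv:2612.09654, 2026.
\bibitem{WS} B. Woodworth and N. Srebro, Tight complexity bounds for optimizing composite objectives, \emph{NeurIPS}, 2016.
\bibitem{XXS} P. Xiao, Z. Xiao and R. Sun, Two symmetrized coordinate descent methods can be $O(n^2)$ times slower than the randomized version, \emph{SIAM J. Optim.} 31 (2021).
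\bibitem{Young} D. M. Young, \emph{Iterative Solution of Large Linear Systems}, Academic Press, 1971.
\end{thebibliography}

\end{document}
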